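\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\bf Extinction of the ice in the Stefan problem: exact rates and profiles without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $N\ge2$, the ice $\{u=0\}$ in the one-phase Stefan problem
$$
\partial_tu-\Delta u+\chi_{\{u>0\}}=0,\qquad u\ge0,\qquad \partial_tu\ge0,
$$
disappears at singular points of the free boundary, where $u$ is close to a polynomial $\frac12x\cdot Ax$. We determine how this happens at every singular point where $A$ has rank $k\ge2$, with no symmetry assumption. The ice is asymptotic to the product of an ellipsoid of $\R^k$ with $\ker A$. The size of the ellipsoid, measured by its capacity, follows an explicit law which depends only on $k$, leading constant included. We also obtain the exact rate of convergence to the polynomial and the asymptotics of the temperature.
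\end{abstract}

\section{Introduction}

We study the extinction of the ice in the one-phase Stefan problem in dimension $N\ge2$. In its usual formulation as a parabolic obstacle problem, it reads
\begin{equation}\label{eq}
\partial_tu-\Delta u+\chi_{\{u>0\}}=0,\qquad u\ge0,\qquad (t,x)\in(-1,1)\times B_1,
\end{equation}
together with
\begin{equation}\label{temp}
\partial_tu>0\quad\text{in }\{u>0\}.
\end{equation}
The function $\partial_tu$ is the temperature and $\{u(t)=0\}$ is the ice at time $t$. By \cite{Ca,CF}, the functions $u$, $\nabla u$ and $\partial_tu$ are continuous and $D^2u$ is locally bounded. In particular, $\partial_tu=0$ on the ice.

The free boundary is smooth near its regular points. At a singular point, which we place at the origin, it is known \cite{Ca,Bl} that
\begin{equation}\label{sing}
u_r(t,x):=r^{-2}u(r^2t,rx)\longrightarrow P(x):=\tfrac12\,x\cdot Ax\quad\text{as }r\to0,
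\end{equation}
locally uniformly, for some symmetric matrix $A\ge0$ with $\tr A=1$. We assume \eqref{eq}--\eqref{sing} throughout, as well as
\begin{equation}\label{rank}
k:=\operatorname{rank}A\ge2 .
\end{equation}
We set $m:=N-k$ and choose coordinates $x=(x',x'')\in\R^k\times\R^m$ in which $A=\operatorname{diag}(A_1,\dots,A_k,0,\dots,0)$. If $k=N$, an isolated piece of ice vanishes at time $t=0$. If $k<N$, the ice is a thin neck or filament near the singular point.

The rate at which the ice vanishes is not given by scaling. Formal expansions \cite{So,AHV,MKR} predict logarithmic corrections to $|t|^{1/2}$ and, for isolated pieces of ice, ellipsoidal shapes. Herrero and Vel\'azquez \cite{HV} constructed radially symmetric solutions with such corrections. Had\v{z}i\'c and Rapha\"el \cite{HR} proved that the rate $|t|^{1/2}\exp(-\sqrt{|\log|t||/2}+O(1))$ is stable among radial solutions in the plane, and Zhang \cite{Zh} obtained the radial rate $4\sqrt\pi\,|t|^{1/2}/|\log|t||$ for $N=3$.

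For general solutions, Figalli, Ros-Oton and Serra \cite{FRS} showed that, under \eqref{rank}, the normalized differences $u_r-P$ accumulate on quadratic caloric polynomials. The first two-sided bounds on the ice without symmetry are due to Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT}. At an isolated singular point in the plane, they trap the ice between discs with radii of the form $|t|^{1/2}\exp(-|\log|t||^{1/2\pm\delta})$, $\delta>0$. They also obtain non-matching logarithmic bounds in higher dimensions. To our knowledge, the exact rate and the shape of the ice have remained open for non-radial solutions. Our first result gives both.

To state it, we recall a classical fact about the potential of ellipsoids, see \cite{DF}. There are positive numbers $a_1,\dots,a_k$, unique up to a common factor, such that
\begin{equation}\label{axes}
A_i=\frac a2\int_0^\infty\frac{ds}{(a_i^2+s)D(s)},\qquad a:=\prod_{j=1}^ka_j,\qquad D(s):=\prod_{j=1}^k(a_j^2+s)^{1/2}.
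\end{equation}
We fix the factor so that $E:=\{\xi\in\R^k:\sum\xi_i^2/a_i^2\le1\}$ has the capacity of the unit ball, that is,
\begin{equation}\label{cap}
a_1+a_2=2\quad\text{if }k=2,\qquad \int_0^\infty\frac{ds}{D(s)}=\frac2{k-2}\quad\text{if }k\ge3 .
\end{equation}
For $k=2$ this gives $(a_1,a_2)=(2A_2,2A_1)$. Denoting Euler's constant by $\gamma$, we set
\begin{equation}\label{rate}
\rho_*(\tau):=\begin{cases}
2e^{-(1+\gamma)/2}\,e^{-\sqrt{\tau/2}}, & k=2,\\[4pt]
\left(\dfrac{2^k\,\Gamma(k/2)}{(k-2)^2\,\tau}\right)^{1/(k-2)}, & k\ge3,
\end{cases}
\qquad r_*(t):=|t|^{1/2}\rho_*(-\log|t|).
\end{equation}

\begin{theorem}[Exact extinction rate and profile]\label{th.ice}
Assume \eqref{eq}--\eqref{rank}, and let $\ve\in(0,1)$ and $R\ge1$. There is $t_0<0$ such that, for $t\in(t_0,0)$ and $|x''|\le R|t|^{1/2}$,
\begin{equation}\label{main}
(1-\ve)r_*(t)E\subset\big\{x':\ |x'|\le R|t|^{1/2},\ u(t,x',x'')=0\big\}\subset(1+\ve)r_*(t)E .
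\end{equation}
If $k=N$, the middle set can be replaced by all the ice at time $t$ in a fixed small ball centered at the origin.
\end{theorem}

Thus the solution enters the asymptotics only through $A$, and the capacity of the cross-section does not even depend on $A$. In the plane, Theorem~\ref{th.ice} covers all singular points of rank two and identifies the term $O(1)$ of \cite{HR}. For $N=3$ it covers both the vanishing of a piece of ice, where $r_*(t)=4\sqrt\pi\,|t|^{1/2}/|\log|t||$, and the pinching of a neck, which follows the planar law.

Our second result describes the solution in the water. For small $r>0$, let
\begin{equation}\label{M}
M(r):=\frac a2\,r^2\log\frac1r\quad\text{if }k=2,\qquad M(r):=\frac{a}{2(k-2)}\,r^2\quad\text{if }k\ge3 .
\end{equation}

\begin{theorem}[Exact rate of convergence]\label{th.water}
Assume \eqref{eq}--\eqref{rank} and set $\theta_*(r):=M(\rho_*(2|\log r|))$. Then, as $r\to0$,
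$$
\frac{u_r(t,x)-P(x)}{\theta_*(r)}\longrightarrow t+\frac{|x'|^2}{2k}\quad\text{in }C^\infty_{loc}(\{t<0,\ x'\ne0\}).
$$
In particular, the temperature satisfies $\partial_tu(r^2t,rx)\sim\theta_*(r)$ on that set.
\end{theorem}

The proofs adapt the energy technique with which Iagar and Lauren\c{c}ot \cite{IL} obtained optimal extinction rates for a singular diffusion equation with gradient absorption. They integrate the mass balance from the current time to the extinction time. They then bound the absorption term by a power of the mass, treating the core and the tail separately. Here the mass is replaced by the second Gaussian moments of $u-P$, and the absorption term by the Gaussian volume of the ice. Barriers built on ellipsoids give an asymptotic equality between the two, which yields the constants.

Two further arguments are needed. When $k<N$, a matrix-valued monotone quantity shows that the cross-section becomes independent of $x''$. When $k=2$, the balance has to be computed to the next order, which we do with two explicit singular test functions. Lemma~\ref{lem.freq} is essentially contained in \cite{FRS}, and we prove it in the form we need. The localization trick in Lemma~\ref{lem.conv} is due to Caffarelli. Projecting on the neutral Hermite modes is a standard device in blow-up problems \cite{FK}, used for the radial Stefan problem in \cite{HV}.

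We point out two restrictions. The case $k=1$, where two melting fronts meet, is of a different nature and is studied in \cite{FRS}. Also, when $k<N$, we describe the ice only for $|x''|=O(|t|^{1/2})$.

\section{Gaussian mass balance}\label{sec.bal}

\subsection{Self-similar variables}

Fix $\zeta\in C_c^\infty(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/4}$. For $\tau\ge1$ and $y=(\xi,z)\in\R^k\times\R^m$, put $(t,x)=(-e^{-\tau},e^{-\tau/2}y)$ and
$$
U(\tau,y):=e^\tau u(t,x),\qquad v(\tau,y):=e^\tau\zeta(x)\big(u(t,x)-P(x)\big),\qquad \Theta(\tau,y):=\zeta(x)\partial_tu(t,x).
$$
The rescaled ice is $K=K(\tau):=\{y:|y|<e^{\tau/2}/4,\ U(\tau,y)=0\}$, and we write $L:=\{\xi=0\}$. With $\A:=-\Delta+\frac12y\cdot\nabla$, we have
\begin{equation}\label{eqv}
\partial_\tau v+\A v-v=\Theta-\Delta v=\chi_K+f,
\end{equation}
where $f$ is bounded and vanishes for $|y|<e^{\tau/2}/4$. On $K$ we have $v=-P$ and $\partial_\tau v=0$. Moreover
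$$
|v|+|\nabla v|+|D^2v|+|\partial_\tau v|\le C(1+|y|^2),
$$
and $v(\tau)\to0$ locally uniformly by \eqref{sing}. In particular, $K(\tau)$ eventually leaves every compact subset of $\R^N\setminus L$.

From now on $\tau$ is large, and $o(\cdot)$, $O(\cdot)$ refer to $\tau\to\infty$. The constants $c$ and $C$ may depend on $u$. Differential identities hold for almost every $\tau$. If $m=0$, everything related to $z$ is to be omitted.

Let $dG:=(4\pi)^{-N/2}e^{-|y|^2/4}dy$, let $dG_m$ be the analogous measure on $\R^m$, and let $\|\cdot\|$ be the norm of $L^2(G)$. The operator $\A$ is self-adjoint in $L^2(G)$. The kernel of $\A-1$ consists of the polynomials $h_B(y):=\frac12y\cdot By-\tr B$ with $B$ symmetric. The projection of $v(\tau)$ on this kernel is $h_{B(\tau)}$, where
$$
B(\tau):=\int v\,\Big(\frac{y\otimes y}4-\frac I2\Big)dG=\int D^2v\,dG .
$$
By \eqref{eqv}, these moments satisfy the balance law
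\begin{equation}\label{bal}
B'=\int_K\Big(\frac{y\otimes y}4-\frac I2\Big)dG+O(e^{-\tau}).
\end{equation}
We denote by $S$ the $m\times m$ block of $B$ corresponding to $z$, and set
$$
H:=\|v\|,\qquad \theta:=\tr B,\qquad \beta:=\tr S,\qquad \alpha:=\theta-\beta .
$$
By dominated convergence, $H\to0$ and $\|\nabla v\|^2=\int v\A v\,dG\to0$.

\subsection{Reduction to the quadratic modes}

\begin{lemma}\label{lem.freq}
The following properties hold.
\begin{itemize}
\item[(a)] For each $\ve>0$, $H(\tau)\ge c_\ve e^{-\ve\tau}$.
\item[(b)] $H(\tau+s)/H(\tau)\to1$, locally uniformly in $s\in\R$.
\item[(c)] $\|v-h_B\|=o(H)$.
\item[(d)] $\displaystyle\int_\tau^\infty\int_{K(s)}P\,dG\,ds\le H(\tau)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\mathcal E(\tau):=2\int_\tau^\infty\|\partial_\tau v\|^2ds$ and $\mathcal Q:=\int_KP\,dG$. Multiplying \eqref{eqv} by $\partial_\tau v$ and by $v$, we obtain
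\begin{equation}\label{en}
\|\nabla v\|^2-H^2=\mathcal E+O(e^{-\tau}),\qquad -\tfrac12(H^2)'=\mathcal E+\mathcal Q+O(e^{-\tau}).
\end{equation}
In particular, $H(s)\le H(\tau)+Ce^{-\tau/2}$ for $s\ge\tau$.

Let $\ve\in(0,1/2)$. Since $k\ge2$, the space $C_c^\infty(\R^N\setminus L)$ is dense in $H^1(G)$. Approximating the constant $1$, we find a smooth domain $\Omega\Subset\R^N\setminus L$ on which the first Dirichlet eigenvalue of $\A$ is less than $\ve$. Fix $y_0\in\Omega$. For large $\tau$, the function $\Theta$ is positive on $\overline\Omega$ by \eqref{temp}, and solves $\partial_\tau\Theta+\A\Theta=0$ there. Comparison with the first eigenfunction gives $\Theta(\tau,y_0)\ge c_\ve e^{-\ve\tau}$. As $u-P$ is caloric in the corresponding region, interior estimates give
$$
\Theta(\tau+1,y_0)\le C\sup_{[\tau,\tau+1]}H\le CH(\tau)+Ce^{-\tau/2}.
$$
This proves (a), and (d) follows by integrating \eqref{en}.

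Next put $n:=\mathcal E/H^2$ and $q:=\mathcal Q/H^2$. By \eqref{en} and (a), $-H'/H=n+q+\eta$ with $\eta=O(e^{-\tau/2})$. Since $|H'|\le\|\partial_\tau v\|$,
$$
n'\le-2\Big(\frac{H'}H\Big)^2-2n\frac{H'}H=-2(n+q+\eta)(q+\eta)\le-q^2+2|\eta|n+2\eta^2 .
$$
Hence $n$ has a finite limit and $q$ is square integrable at infinity. A positive limit would contradict (a). So $n\to0$, and (b) follows.

Finally, let $\tau_j\to\infty$ and $v_j(s):=v(\tau_j+s)/H(\tau_j)$. By \eqref{en}, $v_j(0)$ is bounded in $H^1(G)$. A subsequence therefore converges in $L^2(G)$ to some $h\in H^1(G)$. Since $\int_0^1\|\partial_sv_j\|^2ds\le n(\tau_j)\to0$, we have $v_j(s)\to h$ uniformly for $s\in[0,1]$. Testing \eqref{eqv} with functions in $C_c^\infty(\R^N\setminus L)$ and using their density, we get $\A h=h$. This proves (c).
\end{proof}

By (a), the errors $O(e^{-\tau})$ are smaller than any power of $H$. We use this without further mention.

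\begin{lemma}\label{lem.point}
For each $\ve>0$,
\begin{equation}\label{point}
|v|\le C_\ve He^{\ve|y|^2}\ \text{ in }\R^N,\qquad 0\le\Theta\le C_\ve He^{\ve|y|^2}\ \text{ for }|y|\le\tau .
\end{equation}
Moreover, $(v-h_B)/H\to0$ locally uniformly in $\R^N\setminus L$.
\end{lemma}

\begin{proof}
Since $v\le0$ on $K$, Kato's inequality gives
$$
\partial_\tau|v|+\A|v|-|v|\le|f|\le Ce^{-\tau}|y|^2 .
$$
By Mehler's formula and the Cauchy--Schwarz inequality, $|e^{-s\A}\varphi(y)|\le C_s\|\varphi\|\exp(e^{-s}|y|^2/4)$. Duhamel's formula on $[\tau-s,\tau]$ then yields
$$
|v(\tau,y)|\le C_sH(\tau-s)\exp(e^{-s}|y|^2/4)+C_se^{-\tau}(1+|y|^2).
$$
The first bound follows by taking $s$ large and using Lemma~\ref{lem.freq}.

The temperature is continuous, non-negative, and caloric where it is positive. It is therefore subcaloric. With $r=e^{-\tau/2}$ and $Q:=(-2,-1)\times B_1(y)$, we obtain
$$
\Theta(\tau,y)=\partial_tu_r(-1,y)\le C\int_Q\partial_t(u_r-P)\le C\sup_Q|u_r-P| ,
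$$
and the second bound follows from the first. Finally, interior estimates show that the functions $v(\tau)/H(\tau)$ are equicontinuous on compact subsets of $\R^N\setminus L$. The last claim thus follows from Lemma~\ref{lem.freq}(c).
\end{proof}

\subsection{Integration up to the extinction time}

\begin{lemma}\label{lem.back}
We have $\alpha\ge-CH^2$ and $B=\operatorname{diag}\big(\frac\alpha kI_k,S\big)+O(H^{3/2})$.
\end{lemma}

\begin{proof}
Since $B\to0$, integrating \eqref{bal} gives
\begin{equation}\label{back}
B(\tau)=\int_\tau^\infty\int_{K(s)}\Big(\frac I2-\frac{y\otimes y}4\Big)dG\,ds+O(e^{-\tau}).
\end{equation}
By Lemma~\ref{lem.freq}(d), $\int_\tau^\infty\int_K|\xi|^2dG\,ds\le CH^2$. So the block of $B$ corresponding to $\xi$ equals $\frac12\big(\int_\tau^\infty G(K)\,ds\big)I_k+O(H^2)$. This gives the bound on $\alpha$. As $|B|\le CH$, it also gives $\int_\tau^\infty G(K)\,ds\le CH$. Taking the trace of the block $S$ in \eqref{back}, we then get $\int_\tau^\infty\int_K|z|^2dG\,ds\le CH$. By the Cauchy--Schwarz inequality, the mixed block is $O(H^{3/2})$.
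\end{proof}

\section{Extinction profile}\label{sec.prof}

In this section we compute the cross-sections
$$
K_z=K_z(\tau):=\{\xi\in\R^k:\ |\xi|\le1,\ (\xi,z)\in K(\tau)\}
$$
in terms of the moments $B$.

\subsection{Construction of subsolutions and supersolutions}

For $\xi\in\R^k$ and $r>0$, define
$$
W(\xi):=\frac a4\int_0^\infty\Big(\sum_{i=1}^k\frac{\xi_i^2}{a_i^2+s}-1\Big)_+\frac{ds}{D(s)},\qquad W_r(\xi):=r^2W(\xi/r).
$$
This is the classical solution of the obstacle problem with contact set $E$. It is of class $C^{1,1}$ and vanishes exactly on $E$, and a direct computation gives $\Delta W=1$ outside $E$. By \eqref{axes},
$$
\omega_r(\xi):=P(\xi)-W_r(\xi)=\frac{ar^2}4\int_0^\infty\min\Big\{1,\sum_{i=1}^k\frac{\xi_i^2}{r^2(a_i^2+s)}\Big\}\frac{ds}{D(s)} .
$$
So $\omega_r$ is non-negative and non-decreasing along rays. By \eqref{cap} and \eqref{M},
\begin{equation}\label{omega}
\omega_r/M(r)\to1\quad\text{as }r\to0,\ \text{ locally uniformly in }\R^k\setminus\{0\}.
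\end{equation}

\begin{lemma}\label{lem.comp}
Fix $\tau$ and $z_0$, and let $0<\delta\le\delta_0:=(3N)^{-1/2}$. Set
$$
\mathcal C:=\{|\xi|\le\delta^2,\ |z-z_0|\le\delta\},\qquad \mathcal S:=\{|\xi|=\delta^2,\ |z-z_0|\le\delta\}.
$$
Assume that $\mathcal C\subset\{|y|\le\tau\}$, and that $|v|\le\mu$ and $\Theta\le\mu$ in $\mathcal C$, where $\eta:=(6m\delta^{-2}+1)\mu<1$.
\begin{itemize}
\item[(a)] If $v\ge-\omega_r+3N\delta^2\mu$ on $\mathcal S$, then $K_{z_0}\cap B_{\delta^2}\subset rE$.
\item[(b)] If $v\le-\omega_r-3N\delta^2\mu$ on $\mathcal S$, then $rE\cap B_{\delta^2}\subset K_{z_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
In $\mathcal C$ we have $U=P+v$, $\Delta U\le1+\mu$, and $\Delta U\ge1$ where $U>0$. Also $\eta W_r\le\eta P\le3N\delta^2\mu\le\mu$ there. Consider
$$
W^\pm(\xi,z):=(1\mp\eta)W_r(\xi)\pm3\mu\delta^{-2}|z-z_0|^2 .
$$

In case (a), $W^-\le U$ on $\mathcal S$ by assumption, and $W^-\le P-2\mu\le U$ on $\{|z-z_0|=\delta\}$. Where $W^->U$ we have $W_r>0$, so that $\Delta W^-=1+\mu\ge\Delta U$. The maximum principle gives $W^-\le U$ in $\mathcal C$. Hence $U(\cdot,z_0)>0$ outside $rE$.

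In case (b), $U\le W^+$ on $\mathcal S$. The assumption also implies $\omega_r\le\mu$ for $|\xi|=\delta^2$, hence for $|\xi|\le\delta^2$. Thus $W^+\ge P+\mu\ge U$ on $\{|z-z_0|=\delta\}$. Where $U>W^+$ we have $U>0$, so that $\Delta U\ge1\ge\Delta W^+$. Hence $U\le W^+$ in $\mathcal C$, and $U(\cdot,z_0)=0$ on $rE\cap B_{\delta^2}$.
\end{proof}

\subsection{Control of the tail}

Let $\rho_H$ be the small solution to $M(\rho_H)=H$.

\begin{lemma}\label{lem.tail}
For each $\ve>0$, all points of $K$ satisfy $|\xi|\le C_\ve\rho_He^{\ve|y|^2}$.
\end{lemma}

\begin{proof}
On $K$ we have $c|\xi|^2\le P=|v|\le C_\ve He^{\ve|y|^2}$. This proves the claim if $k\ge3$, and also if $k=2$ and $e^{\ve|y|^2}\ge\log(1/\rho_H)$.

Let now $k=2$ and $y=(\xi,z_0)\in K$ with $e^{\ve|y|^2}\le\log(1/\rho_H)$. The same inequality gives $|\xi|<\delta_0^2$. By \eqref{point}, Lemma~\ref{lem.comp} applies with $\delta=\delta_0$ and $\mu=C_1He^{2\ve|z_0|^2}$, where $C_1$ depends on $\ve$. Take $r:=2C_1^{1/2}\rho_He^{\ve|z_0|^2}$. Then $M(r)=(4+o(1))\mu$, so $\omega_r\ge2\mu$ on $\mathcal S$ by \eqref{omega}. Lemma~\ref{lem.comp}(a) gives $\xi\in rE$.
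\end{proof}

Since $\ve$ is arbitrary, it follows that
\begin{equation}\label{tail}
K_z\subset\{|\xi|\le C_\ve\rho_He^{\ve|z|^2}\},\qquad G(K\cap\{|\xi|>1\})=O(\rho_H^j)\ \text{ for every }j .
\end{equation}
Consequently, for every polynomial $\phi$,
\begin{equation}\label{slice}
\int_K\phi\,dG=(4\pi)^{-k/2}\int|K_z|\,\phi(0,z)\,dG_m+O(\rho_H^{k+1}).
\end{equation}
In particular, $G(K)=O(\rho_H^k)=o(H)$.

\subsection{The temperature controls all the moments}

\begin{lemma}\label{lem.conv}
There is $C>0$ such that $\partial_{\mathbf{ee}}u\ge-C\partial_tu$ almost everywhere near the origin in $\{t\le0\}$, for all unit vectors $\mathbf e\in\ker A$.
\end{lemma}

\begin{proof}
Let $Q_s:=(-s^2,0]\times B_s$. For $h\in(0,1)$, put
$$
w(t,x):=h^{-2}\big(u_r(t,x+h\mathbf e)+u_r(t,x-h\mathbf e)-2u_r(t,x)\big).
$$
This function is supercaloric in $\{u_r>0\}$ and non-negative on $\{u_r=0\}$. Its negative part is thus subcaloric, and $\sup_{Q_1}w_-\le C\int_{Q_3}|\partial_{\mathbf{ee}}u_r|$. The integrand is bounded, and it tends to zero off $\ker A$ as $r\to0$. We can therefore fix $r$ such that $w\ge-\ve_0/2$ in $Q_1$ for all $h$ and $\mathbf e$, where $\ve_0:=1/(8N+8)$.

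By \eqref{temp}, there is $C$ such that $C\partial_tu_r\ge u_r$ on the compact set $\overline{Q_1}\cap\{u_r\ge\ve_0/2\}$. Then $\psi:=C\partial_tu_r+w-u_r\ge-\ve_0$ in $Q_1$. Given $(t_1,x_1)\in Q_{1/2}$, the function
$$
\psi+\frac{|x-x_1|^2+t_1-t}{2N+1}
$$
is supercaloric in $\{u_r>0\}$. In the cylinder $(t_1-\frac14,t_1]\times B_{1/2}(x_1)$, it is non-negative on $\{u_r=0\}$ and on the parabolic boundary. Hence $\psi(t_1,x_1)\ge0$, and we let $h\to0$.
\end{proof}

\begin{lemma}\label{lem.theta}
We have $cH\le\theta\le CH$.
\end{lemma}

\begin{proof}
The upper bound is clear. Integrating the second equality in \eqref{eqv} gives
$$
0\le\int\Theta\,dG=\theta+G(K)+O(e^{-\tau})=\theta+o(H).
$$
Since $S=\int D_z^2v\,dG$, Lemma~\ref{lem.conv} then gives $S\ge-(C|\theta|+o(H))I$. Moreover $\alpha+\tr S=\theta$, and $\alpha\ge-o(H)$ by Lemma~\ref{lem.back}. Therefore $|\alpha|+|S|\le C|\theta|+o(H)$. By Lemmas~\ref{lem.back} and~\ref{lem.freq}(c), $H\le C|B|\le C|\theta|+o(H)$. As $\theta\ge-o(H)$, the lower bound follows.
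\end{proof}

We may now define $\rho=\rho(\tau)$, $\Sigma=\Sigma(\tau)$ and $\kappa=\kappa(\tau)$ by
\begin{equation}\label{defrho}
M(\rho)=\theta,\qquad \Sigma:=S/\theta,\qquad \kappa:=(4\pi)^{-k/2}|E|\rho^k .
\end{equation}
By Lemma~\ref{lem.theta}, $\rho$ is comparable to $\rho_H$ and $\Sigma$ is bounded. Note that
$$
h_B(0,z)=-\theta\,d_\Sigma(z),\qquad d_\Sigma(z):=1-\tfrac12z\cdot\Sigma z .
$$

\begin{lemma}\label{lem.sect}
Let $\ve>0$ and $R>0$. For large $\tau$ and $|z|\le R$, writing $b:=(d_\Sigma(z))_+^{1/2}$, we have
$$
K_z\subset(b+\ve)\rho E,\qquad\text{and}\qquad (b-\ve)\rho E\subset K_z\ \text{ if }b\ge2\ve .
$$
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem.comp} at $z_0=z$ with $\mu=C_R\theta$, as allowed by \eqref{point}. For fixed $\delta$, Lemma~\ref{lem.point} gives
$$
|v+\theta d_\Sigma(z_0)|\le(C_R\delta+o(1))\theta\quad\text{on }\mathcal S,
$$
with $C_R$ independent of $\delta$. For $r=(b\pm\ve)\rho$, \eqref{omega} gives $\omega_r=((b\pm\ve)^2+o(1))\theta$ on $\mathcal S$. Now $(b+\ve)^2\ge d_\Sigma(z_0)+\ve^2$, while $(b-\ve)^2\le d_\Sigma(z_0)-\ve^2$ if $b\ge2\ve$. So, choosing first $\delta$ small and then $\tau$ large, we can apply part (a) with the sign $+$ and part (b) with the sign $-$. Finally, $K_z$ and $rE$ lie in $B_{\delta^2}$ for large $\tau$, by \eqref{tail}.
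\end{proof}

Let $F(s):=s_+^{k/2}$. Combining Lemma~\ref{lem.sect} in the core with \eqref{tail} in the tail, we deduce from \eqref{slice} that, for every polynomial $\phi$,
\begin{equation}\label{volume}
\int_K\phi\,dG=\kappa\Big(\int F(d_\Sigma)\,\phi(0,z)\,dG_m+o(1)\Big).
\end{equation}

\section{Exact extinction rates}\label{sec.rate}

We write $Y(z):=|z|^2/4-m/2$. Gaussian integration by parts gives
\begin{equation}\label{ibp}
\int\varphi\,Y\,dG_m=\frac12\int z\cdot\nabla\varphi\,dG_m=\int\Delta\varphi\,dG_m .
\end{equation}

\subsection{The leading order}

\begin{lemma}\label{lem.ode}
If $k\ge3$, then $\Sigma\to0$. If $k=2$, the positive part of $\Sigma$ tends to $0$. In both cases,
\begin{equation}\label{ode}
\theta'=-\Big(\frac k2+o(1)\Big)\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Since $z\cdot\nabla d_\Sigma=2(d_\Sigma-1)$ and $sF'(s)=\frac k2F(s)$, we infer from \eqref{bal}, \eqref{volume} and \eqref{ibp} that
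\begin{equation}\label{ode0}
\theta'=\kappa\Big(\int F(d_\Sigma)\Big(Y-\frac k2\Big)dG_m+o(1)\Big)=-\kappa\Big(\int F'(d_\Sigma)\,dG_m+o(1)\Big).
\end{equation}
In the same way, $\Sigma'=\frac\kappa\theta\big(\Phi(\Sigma)+o(1)\big)$, where $\Phi$ is the continuous map
$$
\Phi(\Sigma):=\int F(d_\Sigma)\Big[\frac{z\otimes z}4-\frac I2-\Big(Y-\frac k2\Big)\Sigma\Big]dG_m .
$$
In an orthonormal basis where $\Sigma=\operatorname{diag}(\sigma_i)$, the matrix $\Phi(\Sigma)$ is diagonal by symmetry. An integration by parts shows that its entries are
$$
\Phi_{ii}=\sigma_i\int F'(d_\Sigma)\Big(1-\frac{z_i^2}2\Big)dG_m .
$$
The function $1-z_i^2/2$ has mean zero and decreases with $z_i^2$. The function $\sigma_iF'(d_\Sigma)$ is non-increasing in $z_i^2$. Chebyshev's integral inequality in the variable $z_i$ thus gives $\Phi_{ii}\ge0$. The inequality is strict if $\sigma_i>0$, and also if $\sigma_i<0$ and $k\ge3$. Indeed, in these cases $F'(d_\Sigma)$ is not constant in $z_i$ when the other variables are small. Hence $\Phi\ge0$, and $\Phi(\Sigma)=0$ implies $\Sigma=0$ if $k\ge3$, and $\Sigma\le0$ if $k=2$.

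We take $s:=\int^\tau\kappa/\theta$ as a new time. It tends to infinity because $\theta\to0$ and $|\theta'|\le C\kappa$. Let $s_j\to\infty$. A subsequence of $\Sigma(s_j+\cdot)$ converges locally uniformly to a bounded solution $\Sigma_*$ of $d\Sigma_*/ds=\Phi(\Sigma_*)$ on $\R$. This solution is non-decreasing in the sense of symmetric matrices. So it has limits at $\pm\infty$, which are zeros of $\Phi$, and $\Sigma_*(0)$ lies between them. Therefore $\Sigma_*(0)=0$ if $k\ge3$, and $\Sigma_*(0)\le0$ if $k=2$. This proves the first two claims. They imply $\int F'(d_\Sigma)\,dG_m\to k/2$, and \eqref{ode} follows from \eqref{ode0}.
\end{proof}

Both theorems will follow once we know that
\begin{equation}\label{goal}
\Sigma(\tau)\to0\qquad\text{and}\qquad \rho(\tau)/\rho_*(\tau)\to1 .
\end{equation}

\begin{proof}[Proof of \eqref{goal}: the case $k\ge3$]
We have $\theta=a\rho^2/(2(k-2))$ and $|E|=2a\pi^{k/2}/(k\Gamma(k/2))$. So \eqref{ode} becomes
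$$
\big(\rho^{2-k}\big)'=\frac{(k-2)^2}{2^k\,\Gamma(k/2)}+o(1),
$$
and it remains to integrate.
\end{proof}

\subsection{The next order for $k=2$}

Let $k=2$ and $\lambda:=\log(4/\rho^2)$. Then $\kappa=ae^{-\lambda}$ and $\theta=\kappa(\lambda-\log4)$. By \eqref{ode},
\begin{equation}\label{lam}
\lambda'=\frac{1+o(1)}\lambda,\qquad \lambda^2=(2+o(1))\tau .
\end{equation}
This determines $\log\rho$ to leading order only, and it does not give $\Sigma\to0$. We refine the balance law by means of the function
$$
g(\tau,z):=v(\tau,0,z)+\frac1{4\pi}\int_{K_z}\log\frac{|\xi|^2}{\rho^2}\,d\xi .
$$

\begin{lemma}\label{lem.green}
There are locally Lipschitz functions $\tilde\alpha=\alpha+o(\kappa)$ and $\tilde\beta=\beta+o(\kappa)$ such that
\begin{align}
(\lambda-\gamma-1)\,\tilde\alpha'&=-\tilde\alpha-\int g\,dG_m+o(\kappa),\label{ea}\\
(\lambda-\gamma)\,\tilde\beta'&=-\tilde\beta+\int g\,Y\,dG_m+o(\kappa).\label{eb}
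\end{align}
\end{lemma}

\begin{proof}
Let $X:=|\xi|^2/4$, so that $\alpha=\int v(X-1)\,dG$ and $\beta=\int vY\,dG$. Under $G$ the variable $X$ has law $e^{-X}dX$, and $\A\varphi=-X\varphi''-(1-X)\varphi'$ for functions of $X$. Define
$$
\psi:=-\log X-\gamma,\qquad \Psi_1:=(1-X)(\psi-1)-2X,\qquad \Psi_2:=\psi\,Y .
$$
For $X>0$ one computes $\A\psi=-1$, $(\A-1)\Psi_1=X-1$ and $(\A-1)\Psi_2=-Y$. The logarithmic singularity produces a Dirac mass on $L$, so that Green's formula reads
\begin{align*}
\int\Psi_1(\A-1)v\,dG&=\int v(\tau,0,z)\,dG_m+\alpha,\\
\int\Psi_2(\A-1)v\,dG&=\int v(\tau,0,z)\,Y\,dG_m-\beta .
\end{align*}
Next, the values $\Gamma'(1)=-\gamma$, $\Gamma'(2)=1-\gamma$ and $\Gamma'(3)=3-2\gamma$ give $\int\psi\,dG=0$ and $\int(1-X)\Psi_1\,dG=0$. It follows that $\Psi_1$ and $\Psi_2$ are orthogonal to the kernel of $\A-1$. By Lemma~\ref{lem.freq}(c),
$$
R_i:=\int v\Psi_i\,dG=o(\theta),\qquad i=1,2 .
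$$

We now write $\psi=\lambda-\gamma-\log(|\xi|^2/\rho^2)$. From \eqref{bal} and \eqref{tail} we get
\begin{align*}
\int_K\Psi_1\,dG&=-(\lambda-\gamma-1)\alpha'-\frac1{4\pi}\int\!\!\int_{K_z}\log\frac{|\xi|^2}{\rho^2}\,d\xi\,dG_m+O(\rho^3),\\
\int_K\Psi_2\,dG&=(\lambda-\gamma)\beta'-\frac1{4\pi}\int\!\!\int_{K_z}\log\frac{|\xi|^2}{\rho^2}\,d\xi\;Y\,dG_m+O(\rho^3).
\end{align*}
Testing \eqref{eqv} with $\Psi_1$ and $\Psi_2$ therefore gives
\begin{align*}
(\lambda-\gamma-1)\alpha'+R_1'&=-\alpha-\int g\,dG_m+O(\rho^3),\\
(\lambda-\gamma)\beta'-R_2'&=-\beta+\int gY\,dG_m+O(\rho^3).
\end{align*}
Since $R_i/\lambda=o(\kappa)$ and $\lambda'$ is bounded, the functions $\tilde\alpha:=\alpha+R_1/(\lambda-\gamma-1)$ and $\tilde\beta:=\beta-R_2/(\lambda-\gamma)$ have the required properties.
\end{proof}

\begin{proof}[Proof of \eqref{goal}: the case $k=2$]
Let $\Sigma_-\ge0$ be the negative part of $\Sigma$, and set
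$$
\sigma:=\tr\Sigma_-,\qquad d(z):=1+\tfrac12z\cdot\Sigma_-z\ge1 .
$$
By Lemma~\ref{lem.ode}, $\Sigma=-\Sigma_-+o(1)$. Hence $\beta=-(\sigma+o(1))\theta$ and $\alpha=(1+\sigma+o(1))\theta$.

\medskip
\noindent\textbf{The function $g$.} Elliptic polar coordinates and \eqref{cap} give
$$
\frac1{|E|}\int_E\log|\xi|^2d\xi=2\log\frac{a_1+a_2}2-1=-1 .
$$
For $z$ in a bounded set and large $\tau$, Lemma~\ref{lem.sect} shows that $v(\tau,0,z)=0$, and that $K_z$ lies between the sets $(\sqrt d\pm o(1))\rho E$. Therefore
$$
\hat g:=\frac g\kappa-(d\log d-d)\longrightarrow0\quad\text{locally uniformly in }z .
$$
For all $z$ we have $v(\tau,0,z)\ge0$, and thus $g\ge-\rho^2/4$. Hence $\hat g\ge-C(1+|z|^4)$, and dominated convergence gives
\begin{equation}\label{gneg}
\int\hat g_-\,(1+|z|^2)\,dG_m\to0 .
\end{equation}
We have no such bound for the positive part, and we keep track of $\mathcal T:=\int\hat g_+\,dG_m$. However, $|g|\le C_\ve\theta e^{\ve|z|^2}$ by \eqref{point} and \eqref{tail}, so that $\int|g|\,dG_m=o(\theta)$. Thus \eqref{ea} gives
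\begin{equation}\label{ea1}
\tilde\alpha'=-(1+\sigma+o(1))\kappa .
\end{equation}

\medskip
\noindent\textbf{Convergence of $\Sigma$.} Let $J:=\tilde\beta/\tilde\alpha=J_0+o(1)$, where $J_0:=-\sigma/(1+\sigma)$. By \eqref{ea}, \eqref{eb} and \eqref{ea1},
\begin{align}
(\lambda-\gamma)\tilde\alpha J'&=\int g\,(Y+J)\,dG_m-J\tilde\alpha'+o(\kappa)\nonumber\\
&=\int g\,(Y+J)\,dG_m-\sigma\kappa+o(\kappa).\label{J}
\end{align}
Since $J$ is bounded, $Y+J\ge1$ outside a fixed ball. Together with \eqref{gneg}, this gives
$$
\int\hat g\,(Y+J)\,dG_m\ge\mathcal T-o(1).
$$
To compute the main part of \eqref{J}, set $\mathcal I:=\int|\nabla d|^2d^{-1}dG_m$. We have $\Delta d=\sigma$ and $\A d=d-1-\sigma$. Using \eqref{ibp} and the identity $\int\A d\,\log d\,dG_m=\mathcal I$, we find
\begin{gather*}
\int d\,(Y+J_0)\,dG_m=0,\qquad \int d\log d\,dG_m=(1+\sigma)\int\log d\,dG_m+\mathcal I,\\
\int Y\,d\log d\,dG_m=\sigma\int\log d\,dG_m+\sigma+\mathcal I .
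\end{gather*}
Consequently,
$$
\int(d\log d-d)(Y+J_0)\,dG_m-\sigma=\frac{\mathcal I}{1+\sigma}\ge c\sigma^2 .
$$
By \eqref{lam}, $(\lambda-\gamma)\tilde\alpha/\kappa$ is comparable to $\tau$. We thus deduce from \eqref{J} that
\begin{equation}\label{J2}
\tau J'\ge c\,(\sigma^2+\mathcal T)-o(1).
\end{equation}
Given $\ve>0$, it follows that $\tau J'\ge c\ve^2$ whenever $\tau$ is large and $J\le-\ve$. So $\liminf J\ge0$. Since $J=-\sigma/(1+\sigma)+o(1)$, we conclude that $J\to0$ and $\sigma\to0$, that is, $\Sigma\to0$.

Integrating \eqref{J2} now gives $\int_\tau^{2\tau}\mathcal T\,ds/s\to0$. Summing over dyadic intervals, we obtain, for a fixed large $\tau_0$,
\begin{equation}\label{T}
\int_{\tau_0}^\tau\frac{\mathcal T(s)}{\sqrt s}\,ds=o(\sqrt\tau).
\end{equation}

\medskip
\noindent\textbf{The constant.} Since $\sigma\to0$, we have $\int g\,dG_m=\kappa(-1+\mathcal T+o(1))$ and $\tilde\alpha=(1+o(1))a\lambda e^{-\lambda}$. Define $\tilde\lambda>1$ by $\tilde\alpha=a\tilde\lambda e^{-\tilde\lambda}$, so that $\tilde\lambda=\lambda+o(1)$. By \eqref{ea1}, replacing $\lambda$ by $\tilde\lambda$ in \eqref{ea} costs only $o(\kappa)$. Hence
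$$
(\tilde\lambda-\gamma-1)\tilde\alpha'=-a(\tilde\lambda-1)e^{-\tilde\lambda}-\kappa\mathcal T+o(\kappa).
$$
As $\tilde\alpha'=-a(\tilde\lambda-1)e^{-\tilde\lambda}\tilde\lambda'$, this reads
$$
(\tilde\lambda-\gamma-1)\tilde\lambda'=1+\frac{O(\mathcal T)+o(1)}{\lambda}.
$$
By \eqref{lam} and \eqref{T}, integration gives $(\tilde\lambda-\gamma-1)^2=2\tau+o(\sqrt\tau)$. Therefore
$$
\lambda=\sqrt{2\tau}+1+\gamma+o(1),
$$
and $\rho=2e^{-\lambda/2}\sim\rho_*$.
\end{proof}

\subsection{Proofs of Theorems~\ref{th.ice} and~\ref{th.water}}

\begin{proof}[Proof of Theorem~\ref{th.ice}]
By \eqref{goal} and Lemma~\ref{lem.sect},
$$
(1-\ve)\rho_*E\subset K_z\subset(1+\ve)\rho_*E
$$
for $|z|\le R$ and large $\tau$. Moreover, $K$ eventually avoids the set $\{1\le|\xi|\le R,\ |z|\le R\}$. In the original variables, this is \eqref{main}.

If $k=N$, then \eqref{sing} gives $c|x|^2\le P(x)=o(|x|^2+|t|)$ on the ice as $(t,x)\to0$. The ice in a fixed small ball is thus contained in $\{|x|\le|t|^{1/2}\}$ for $t$ close to $0$, which proves the last claim.
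\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.water}]
By \eqref{goal} and Lemma~\ref{lem.back}, $B/\theta\to\operatorname{diag}(I_k/k,0)$ and $\theta\sim M(\rho_*)$. Lemma~\ref{lem.point} then gives
$$
\frac{v(\tau,y)}{M(\rho_*(\tau))}\longrightarrow\frac{|\xi|^2}{2k}-1\quad\text{locally uniformly in }\R^N\setminus L .
$$
For $t<0$ and $r=e^{-\tau/2}$ small, we have
$$
u_r(t,x)-P(x)=|t|\,v\big(\tau-\log|t|,\,x/|t|^{1/2}\big).
$$
Since $\rho_*(\tau+s)/\rho_*(\tau)\to1$ locally uniformly in $s$, the claimed convergence holds locally uniformly in $\{t<0,\ x'\neq0\}$. On each compact subset of this set, $u_r-P$ is caloric for small $r$. All derivatives therefore converge as well.
\end{proof}

\end{document}
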